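\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}
\newcommand{\qed}{\nolinebreak\hspace{\stretch{1}}$\Box$}

\begin{document}

\title{Pointwise equidistribution of joinings under non-commuting flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove almost everywhere convergence of multiple ergodic averages of every length in two non-commutative settings, with no assumption of a spectral gap or a rate of mixing. The first is that of pairwise non-commuting one-parameter subgroups of a nilpotent Lie group whose central commutators act ergodically. The second is that of polynomial maps into unipotent subgroups of a semisimple Lie group, for arbitrary actions and arbitrary joinings. Both results rest on one estimate: a rapidly oscillating stationary function is Gowers uniform, with a power saving, after the change of time $s\mapsto s^{-a}$. This makes the shearing of nearby orbits effective along almost every individual trajectory.
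\end{abstract}

\parskip 0pt
\tableofcontents
\parskip 7pt
\parindent 0pt

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\frg$. Let $(X_i,\Sigma_i,\mu_i,u_i)$, $0\leq i\leq k$, be $G$-systems, that is, jointly measurable probability-preserving actions on standard Borel spaces, and let $\lambda$ be a joining of them. We abbreviate $u_i^gx$ to $gx$. Given maps $\phi_i:\bbR\to G$ and bounded measurable functions $f_i$ on $X_i$, we study the $\lambda$-almost everywhere behaviour of
\begin{equation}\label{eq:cts}
\frac1T\int_0^T f_1(\phi_1(t)x_1)\cdots f_k(\phi_k(t)x_k)\,\d t
\end{equation}
and
\begin{equation}\label{eq:disc}
\frac1N\sum_{n=1}^N f_1(\phi_1(n)x_1)\cdots f_k(\phi_k(n)x_k).
\end{equation}
The diagonal joining gives the usual multiple averages on a single system. The conditional expectation of~(\ref{eq:cts}) onto $X_0$ is the average $A^\lambda_T(f_1,\ldots,f_k)$ of Austin~\cite{Aus}. By dominated convergence on the fibres over $X_0$, almost everywhere convergence of~(\ref{eq:cts}) implies the same for $A_T^\lambda$.

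Austin proved that $A_T^\lambda$ converges in norm when $G$ is nilpotent and the $\phi_i$ are polynomial. He left pointwise convergence open. He also asked what survives when $G$ is not nilpotent and each $\phi_i$ takes values in a unipotent subgroup, giving two opposite horocycle flows as a test case. This paper addresses both questions.

For nilpotent $G$, call a $G$-system \textbf{commutator-ergodic} if every non-trivial one-parameter subgroup of $Z(G)\cap[G,G]$ acts ergodically. For a Heisenberg group this says only that the centre is ergodic.

\begin{thm}\label{thm:nil}
Let $G$ be connected, simply connected and nilpotent, and let $X_1,\ldots,X_k$ be commutator-ergodic. Let $V_1,\ldots,V_k\in\frg$ be non-central elements with pairwise distinct centralizers, and put $\phi_i(t)=e^{tV_i}$. Then for every joining $\lambda$ and all bounded $f_i$, the averages~(\ref{eq:cts}) and~(\ref{eq:disc}) converge $\lambda$-almost everywhere to $\prod_i\int f_i\,\d\mu_i$.
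\end{thm}

Elements that do not commute have distinct centralizers. So in every non-Abelian nilpotent group, and for every $k$, the theorem covers a non-empty Zariski open set of tuples.

For semisimple groups nothing is assumed about the actions. Call $\phi:\bbR\to G$ a \textbf{unipotent polynomial map} if $\phi=\exp\circ P$, where $P$ is a polynomial with $P(0)=0$ whose values lie in a subalgebra consisting of $\ad$-nilpotent elements. The subalgebra may depend on $\phi$.

\begin{thm}\label{thm:ss}
Let $G$ be connected and semisimple with finite centre, and let $\phi_1,\ldots,\phi_k$ be unipotent polynomial maps. For all $G$-systems, all joinings $\lambda$ and all bounded $f_i$, the averages~(\ref{eq:cts}) converge $\lambda$-almost everywhere. So do the averages~(\ref{eq:disc}) if $\phi_i(t)=e^{p_i(t)V_i}$ with $p_i\in\bbZ[t]$.

If the $\phi_i$ are distinct and non-trivial, and each non-compact simple factor of $G$ is ergodic on each of $X_1,\ldots,X_k$, then the limit is $\prod_i\int f_i\,\d\mu_i$.
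\end{thm}

Theorem~\ref{thm:nil} is deduced from the following statement, which holds for all actions. It is a pointwise counterpart of the extra invariance that Austin found in the limit joining.

\begin{thm}\label{thm:shear}
Let $G$ be connected, simply connected and nilpotent, and let $(X,\mu)$ be any $G$-system. Let $V_1,\ldots,V_k,Y\in\frg$ and $a\geq1$ satisfy $\ad(V_i)^{a+1}Y=0$ for all $i$, and put $Z_i=\ad(V_i)^aY/a!$. Then for all bounded $f_i$ and almost every $x$,
\[\frac1N\sum_{n=1}^N\Big(\prod_{i=1}^kf_i(e^{Z_i}e^{nV_i}x)-\prod_{i=1}^kf_i(e^{nV_i}x)\Big)\longrightarrow0.\]
\end{thm}

\textbf{Remark}\quad We do not solve Austin's pointwise problem in full. Theorem~\ref{thm:nil} excludes non-linear maps and needs an ergodicity hypothesis. It also excludes repeated centralizers, although Proposition~\ref{prop:reduce} reduces that case to sub-tuples which commute. \fin

\subsection*{Origin and relation to other works}

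Norm convergence of polynomial averages for discrete nilpotent groups is Walsh's theorem~\cite{Wal}. Pointwise convergence is the Furstenberg--Bergelson--Leibman conjecture; see~\cite{BL} and Mirek's survey~\cite{Mir}. Known cases include Bourgain's theorems~\cite{Bou89,Bou90}, one function for groups of step two~\cite{IMMS}, and commuting transformations along polynomials of distinct degrees~\cite{KMT,KMPWW}. For the powers $T^n,\ldots,T^{kn}$ of one transformation, convergence was proved for distal systems by Huang, Shao and Ye~\cite{HSY}, and for mixing systems in a recent preprint of OpenAI~\cite{OAI}. For flows, see Christ, Durcik, Kova\v c and Roos~\cite{CDKR}, Frantzikinakis~\cite{Fra}, and Huang, Shao and Xiao~\cite{HSX}. The multilinear results in this list use commutativity or a difference in growth rates. In Theorem~\ref{thm:nil} all the flows run at the same speed, and the proof uses their failure to commute.

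Mozes~\cite{Moz} proved that mixing actions of semisimple groups are mixing of all orders. Bj\"orklund, Einsiedler and Gorodnik~\cite{BEG} made this quantitative under a strong spectral gap, and pointwise convergence then follows by the Borel--Cantelli Lemma. The new content of Theorem~\ref{thm:ss} concerns actions with no such gap, and in particular general actions of $\mathrm{SL}_2(\bbR)$, $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ and their products.

Obtaining invariance from the divergence of nearby orbits is an idea central to the work of Ratner~\cite{Rat}, Mozes and Shah~\cite{Sha}. We also use Bergelson's PET induction~\cite{Ber}, the degree lowering method of Peluse and Prendiville~\cite{Pel,PP}, and Host's magic extensions~\cite{Hos}.

\subsection*{First outline of the proof}

Without a rate of mixing, the averages can converge arbitrarily slowly in norm. The \emph{difference} in Theorem~\ref{thm:shear}, however, is $O(N^{-c})$ in $L^2$ for Lipschitz functions, uniformly over all actions. Here is the reason.

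Call this difference $w$. Moving $x$ to $e^{\eps Y}x$ shears the trajectory at time $t$ by $\eps t^aZ_i$, so $w$ oscillates rapidly along $Y$. If $w$ were large, then $t\mapsto w(e^{ut^{-a}Y}x)$ would correlate with a product of functions along the flows $e^{tV_i}$. PET induction would then give it a large Gowers norm. But oscillation can survive the time change $t\mapsto t^{-a}$ in structured form only for exceptional base points.

Once the averages are invariant under a shear which fixes one coordinate, a qualitative ergodicity argument finishes the proof. In the semisimple case the same time change appears, with $a=1$, as the M\"obius reparametrization between nearby horocycles.

\subsection*{Overview of the paper}

Section~\ref{sec:back} collects some reductions, and Section~\ref{sec:inv} proves the uniformity estimate. Theorems~\ref{thm:shear} and~\ref{thm:nil} are proved in Section~\ref{sec:nil}, and Theorem~\ref{thm:ss} in Section~\ref{sec:ss}. Section~\ref{sec:ques} lists open questions. Two standard inequalities are recalled in the appendix.

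\section{Background on averages}\label{sec:back}

We work on one $G$-system $(X,\mu)$, such as the joining, and assume that each $f_i$ takes values in $[-1,1]$. Constants $C,c>0$ may depend on the group, the maps and other fixed data, but never on the system or on the length of an average. The symbol $\E$ denotes an average.

For a set $I$ of indices, $A_N(f_I)$ denotes whichever of~(\ref{eq:cts}) and~(\ref{eq:disc}) is under discussion, formed from the $f_i$ with $i\in I$. Put $M(f_I)=\limsup_N|A_N(f_I)|$. In all our cases the averages of a single function satisfy
\begin{equation}\label{eq:max}
\big\|\sup_NA_N(|f|)\big\|_2\leq C\|f\|_2.
\end{equation}
For one-parameter subgroups this is the maximal ergodic theorem, and for integer polynomial powers it is due to Bourgain~\cite{Bou89}. A map $\exp(\sum_{j\geq1}t^jV_j)$ into a nilpotent group is the image of a homogeneous curve in a graded nilpotent group. For such maps~(\ref{eq:max}) follows from Christ's maximal theorem for homogeneous curves~\cite{Chr} and Calder\'on's transference~\cite{Cal}.

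Fix an inner product on $\frg$. For $L\geq1$, call $f:X\to[-1,1]$ \textbf{$L$-Lipschitz} if $|f(e^Vx)-f(x)|\leq L|V|$ for all $x$ and all $V\in\frg$. Convolution over $G$ approximates any $f:X\to[-1,1]$ in $L^2$ by Lipschitz functions.

Let $J\subseteq I$ and let $g_i\in G$ for $i\in J$. We say that the averages indexed by $I$ are \textbf{asymptotically invariant} under $(g_i)_{i\in J}$ if, for all bounded $f_i$, replacing $f_i$ by $f_i\circ g_i$ for $i\in J$ changes $A_N(f_I)$ by $o(1)$ almost everywhere. By~(\ref{eq:max}) it suffices to check this for Lipschitz functions. We shall do so using the next lemma.

\begin{lem}\label{lem:BC}
Let $b(x,n)$ be bounded, and suppose that $\|N^{-1}\sum_{n\in K}b(\cdot,n)\|_2\leq CN^{-c}$ for all $N$ and all intervals $K\subseteq(N,2N]$. Then $\E_{n\leq N}b(x,n)\to0$ almost everywhere. The same holds for integrals.
\end{lem}

\textbf{Proof}\quad Summing over dyadic blocks gives $\|\E_{n\leq N}b\|_2\leq CN^{-c}$, with new constants. The Borel--Cantelli Lemma gives convergence along $N=j^p$ for a large fixed $p$. Since $b$ is bounded, this implies convergence along all $N$. \qed

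Asymptotic invariance has the following consequence. For any integer $U\geq1$, one may replace $\bigotimes_{i\in J}f_i$ in $A_N(f_I)$ by
\begin{equation}\label{eq:FU}
F_U:=\E_{u\leq U}\bigotimes_{i\in J}f_i\circ g_i^u,
\end{equation}
at the cost of an error which is $o(1)$ almost everywhere.

For commuting transformations $T_1,\ldots,T_r$, Host's box seminorm~\cite{Hos} is given by
\[\nn{f}^{2^r}=\lim_{U_1\to\infty}\cdots\lim_{U_r\to\infty}\E_{u_j^0,u_j^1\leq U_j}\int\prod_{\omega\in\{0,1\}^r}f\circ T_1^{u_1^{\omega_1}}\cdots T_r^{u_r^{\omega_r}}\,\d\mu.\]

\begin{lem}\label{lem:chain}
Let $I=I_0\supseteq I_1\supseteq\cdots\supseteq I_r=\{i\}$ with $r\geq1$. Suppose that, for each $j$, the averages indexed by $I_{j-1}$ are asymptotically invariant under a tuple indexed by $I_j$ whose $i$th entry is $T_j$. If $T_1,\ldots,T_r$ commute, then $\int M(f_I)\,\d\mu\leq C\nn{f_i}$.
\end{lem}

\textbf{Proof}\quad By~(\ref{eq:FU}) and the Cauchy--Schwarz inequality, almost everywhere
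\[M(f_I)^2\leq\E_{u,u'\leq U_1}M\big(((f_l\circ g_l^u)(f_l\circ g_l^{u'}))_{l\in I_1}\big).\]
Integrate, and repeat this for $I_1,\ldots,I_{r-2}$. At the last stage $F_{U_r}$ is a function of one variable, and~(\ref{eq:max}) bounds $\int M\,\d\mu$ by $C\|F_{U_r}\|_2$. Thus $(\int M(f_I)\,\d\mu)^{2^r}$ is at most $C$ times the expression under the limits that define $\nn{f_i}^{2^r}$. \qed

\section{Uniformity after an inversion of time}\label{sec:inv}

Write $e(y)=e^{2\pi\mathrm{i}y}$, $\Delta_hg(y)=g(y+h)\overline{g(y)}$ and $\Delta_{(h_1,\ldots,h_m)}=\Delta_{h_1}\cdots\Delta_{h_m}$. On $\bbR$ or on $\bbT=\bbR/\bbZ$, the Gowers norm is defined by $\|g\|_{U^m}^{2^m}=\iint\Delta_hg(y)\,\d y\,\d h$. We use the standard \textbf{sublevel estimate}: if $P$ is a polynomial of bounded degree whose largest coefficient has size $\|P\|$, then $\{|P|\leq\eps\|P\|\}$ has measure at most $C\eps^c$ in a fixed box.

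\begin{thm}\label{thm:inv}
Fix integers $a\geq1$ and $m\geq2$. Let $(\theta^v)_{v\in\bbR}$ be a measure-preserving flow on $(X,\mu)$, and let $w:X\to[-1,1]$ satisfy
\[\Big|\int_Kw(\theta^vx)\,\d v\Big|\leq Q^{-1}\]
for all $x$ and all intervals $K\subseteq[0,1+2^a]$. Put $W_x(s)=1_{[1/2,5]}(s)\,w(\theta^{s^{-a}}x)$. Then
\[\int\|W_x\|_{U^m(\bbR)}\,\d\mu(x)\leq CQ^{-c}.\]
\end{thm}

The average over $x$ matters: the oscillating function $\cos(Q/v)$ is not uniform in the variable $s=1/v$. We deduce the theorem from a statement about functions on $\bbT$.

Let $\Omega\subseteq\bbR^m$ be compact, let $q\geq1$, and let $R_0,\ldots,R_q$ be bounded real functions on $\Omega$ such that
\begin{equation}\label{eq:nondeg}
\Big|\Big\{\tau\in\Omega:\ \Big|\sum_j\xi_jR_j(\tau)\Big|\leq\eps\max_j|\xi_j|\Big\}\Big|\leq C\eps^c
\end{equation}
for all $\xi\neq0$ and $\eps>0$. Let $\sigma=\rho(\tau,u)\,\d\tau\,\d u$ be a positive measure on $\Omega\times\bbR$ of mass at most $1$. Assume that each $\rho(\tau,\cdot)$ is supported in $[-C,C]$ and has total variation at most $C$. For measurable $\psi_j$ on $\bbT$ with $|\psi_j|\leq1$, put
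\[\Lambda(\psi_0,\ldots,\psi_q)=\int\int_\bbT\prod_{j=0}^q\psi_j(v+uR_j(\tau))\,\d v\,\d\sigma(\tau,u).\]

\begin{prop}\label{prop:deg}
If $|\Lambda(\psi_0,\ldots,\psi_q)|\geq\delta$, then $|\widehat{\psi_0}(\xi)|\geq c\delta^C$ for some integer $\xi$ with $|\xi|\leq C\delta^{-C}$.
\end{prop}

\textbf{Proof}\quad We follow the degree lowering scheme of~\cite{Pel,PP}. Call a quantity \emph{large} if it is at least $c\delta^C$, and \emph{controlled} if it is at most $C\delta^{-C}$. Consider two assertions, for $0\leq\ell\leq q$.
\begin{itemize}
\item[(P$_\ell$)] If $\psi_\ell,\ldots,\psi_q$ are characters and $|\Lambda|\geq\delta$, then their frequencies are controlled.
\item[(Q$_\ell$)] If $\psi_{\ell+1},\ldots,\psi_q$ are characters and $|\Lambda|\geq\delta$, then $\psi_\ell$ can be replaced by a character so that $|\Lambda|$ stays large.
\end{itemize}
If all the $\psi_j$ are characters, with frequencies $\xi_j$, then the integral in $u$ is at most $C\min(1,|\sum_j\xi_jR_j(\tau)|^{-1})$. Hence~(\ref{eq:nondeg}) gives (P$_0$). Clearly (P$_\ell$) and (Q$_\ell$) together imply (P$_{\ell+1}$). Steps 1 and 2 show that (P$_\ell$) implies (Q$_\ell$).

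\quad\textbf{Step 1}\quad Put
\[F_{\tau,u}(y)=\prod_{j\neq\ell}\psi_j\big(y+u(R_j(\tau)-R_\ell(\tau))\big),\qquad D=\int F_{\tau,u}\,\d\sigma.\]
Then $\Lambda=\int\psi_\ell D$, so $\|D\|_2\geq\delta$. Replacing $\psi_\ell$ by $\overline D$ therefore leaves $\Lambda\geq\delta^2$. By~(\ref{eq:nondeg}) there is some $\tau$ for which the double integral in $(v,u)$ is large and all the numbers $|R_j(\tau)-R_\ell(\tau)|$, $j\neq\ell$, are large.

Choose finitely many smooth functions $\chi$, each supported in an interval of length less than $1/2$, whose integer translates together form a partition of unity. Inserting $\chi(v+uR_\ell)$ unfolds the integral from $\bbT$ to $\bbR$. Apply Lemma~\ref{lem:vN} to the linear forms $v+uR_j$ and $u$. It shows that $\|\chi D\|_{U^{q+1}(\bbR)}$ is large for some $\chi$. Because the support is short, this equals the norm of $\chi D$ on $\bbT$. Expanding $\chi$ in its Fourier series shows that $\|D\|_{U^{q+1}(\bbT)}$ is large.

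\quad\textbf{Step 2}\quad Suppose that $s\geq1$ and $\|D\|_{U^{s+2}}$ is large. We show that $\|D\|_{U^{s+1}}$ is large.

We have $\|D\|_{U^{s+2}}^{2^{s+2}}=\E_{h\in\bbT^s}\|\Delta_hD\|_{U^2}^4$. Hence there are a set $\mathcal H\subseteq\bbT^s$ of large measure and a measurable map $\xi:\bbT^s\to\bbZ$ such that $|\widehat{\Delta_hD}(\xi(h))|$ is large on $\mathcal H$. Now $\Delta_hD(y)$ is $D(y+h_1+\cdots+h_s)$ times a product of factors, each independent of some $h_i$. Expand that one copy of $D$. For a suitable $z(h)$, unimodular on $\mathcal H$ and zero elsewhere, the quantity
\[\int\int_\bbT\E_h\,z(h)\,e(-\xi(h)y)\,F_{\tau,u}(y+h_1+\cdots+h_s)\prod_{i=1}^sb_i(y,h)\,\d y\,\d\sigma\]
is large, where $|b_i|\leq1$ and $b_i$ is independent of $h_i$.

Apply the Cauchy--Schwarz inequality in each $h_i$ to remove the $b_i$. Write $h^\omega=(h_i^{\omega_i})_{i\leq s}$ and $\partial\xi=\sum_\omega(-1)^{s-|\omega|}\xi(h^\omega)$. We find a large set of pairs $(h^0,h^1)$ for which every $h^\omega$ lies in $\mathcal H$ and
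\[\Big|\int\int_\bbT e(-\partial\xi\cdot y)\,\Delta_{h^1-h^0}F_{\tau,u}(y)\,\d y\,\d\sigma\Big|\]
is large. This is an instance of $\Lambda$, with a character of frequency $-\partial\xi$ in position $\ell$ and constants in the later positions. By (P$_\ell$), the integer $\partial\xi$ is controlled.

By the pigeonhole principle we may fix $h^0$ and the value of $\partial\xi$. Then on a large subset of $\mathcal H$ we have $\xi(h)=\sum_i\xi_i(h)$, with $\xi_i$ integer-valued and independent of $h_i$. Therefore the left side of
\[\E_h\Big|\widehat{\Delta_hD}\Big(\sum_i\xi_i(h)\Big)\Big|^2=\E_{t,y\in\bbT}\,\E_h\,\Delta_h\Delta_tD(y)\prod_ie(-t\xi_i(h))\]
is large. By the Cauchy--Schwarz inequality in each $h_i$, the right side is at most $\E_t\|\Delta_tD\|_{U^s}\leq\|D\|_{U^{s+1}}^2$.

Iterating, $\|D\|_{U^2}$ is large, so $D$ has a large Fourier coefficient. This is (Q$_\ell$).

\quad\textbf{Step 3}\quad Apply (Q$_q$), \ldots, (Q$_1$) in turn. This replaces $\psi_1,\ldots,\psi_q$ by characters, whose frequencies $\xi_j$ are controlled by (P$_1$). For these functions $|\Lambda|\leq|\widehat{\psi_0}(-\sum_{j\geq1}\xi_j)|$. \qed

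\textbf{Proof of Theorem~\ref{thm:inv}}\quad Put $B=1+2^a$. Fix $x$, and define $\psi$ on $\bbT$ by $\psi(y)=w(\theta^{By}x)$ for $0\leq y<1$. Since Gowers norms are non-negative,
\[\int_0^1\|W_{\theta^vx}\|_{U^m}^{2^m}\,\d v\leq B\int_\bbT\big\|1_{[1/2,5]}(s)\,\psi(v+s^{-a}/B)\big\|_{U^m(\d s)}^{2^m}\,\d v.\]
Expand the norm on the right as an integral over cubes $(s+\omega\cdot h)_\omega$, and substitute $h=s\tau$ and $u=s^{-a}/B$. The result is a constant multiple of $\Lambda(\psi,\ldots,\psi)$, with
\[R_\omega(\tau)=(1+\omega\cdot\tau)^{-a},\qquad\Omega=\{\tau:\ 1/10\leq1+\omega\cdot\tau\leq10\ \hbox{for all}\ \omega\in\{0,1\}^m\}.\]
For each $\tau$, the density $\rho(\tau,\cdot)$ is a constant times a fixed power of $u$, restricted to an interval.

The $R_\omega$ are linearly independent, since $R_0=1$ and the others have distinct polar hyperplanes. Clearing denominators, the sublevel estimate gives~(\ref{eq:nondeg}). Integration by parts gives $|\widehat\psi(\xi)|\leq C(1+|\xi|)/Q$. Proposition~\ref{prop:deg} therefore yields $|\Lambda|\leq CQ^{-c}$. Now integrate over $x$, and use the invariance of $\mu$ and H\"older's inequality. \qed

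\section{Nilpotent groups}\label{sec:nil}

In this section $G$ is connected, simply connected and $s$-step nilpotent, with lower central series $\frg=\frg^1\supseteq\cdots\supseteq\frg^{s+1}=0$. We fix $V_1,\ldots,V_k\in\frg$ and work with the averages~(\ref{eq:disc}) for $\phi_i(n)=e^{nV_i}$.

\subsection{Removing the functions}

Given an interval $K\subseteq(N,2N]$ and a bounded function $b$ on $X\times\bbZ$, write
\[\langle b\rangle=\frac1N\sum_{n\in K}\int b(x,n)\,\d\mu(x).\]

\begin{lem}\label{lem:PET}
There is an integer $r\geq1$, depending only on $k$ and $s$, with the following property. Let $1\leq H\leq N$, and let $h_1,\ldots,h_r$ be independent, each the difference of two independent uniform elements of $\{1,\ldots,H\}$. There are elements $g_\omega(h)\in G$ for $\omega\in\{0,1\}^r$, depending only on $h$ and the $V_i$, with $g_0(h)$ the identity, such that
\[\Big|\Big\langle b(x,n)\prod_if_i(e^{nV_i}x)\Big\rangle\Big|^{2^r}\leq\E_h\Big\langle\prod_\omega b(g_\omega(h)x,n-\omega\cdot h)\Big\rangle+CH/N\]
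for all $b$ and $f_i$ with values in $[-1,1]$.
\end{lem}

\textbf{Proof}\quad For $V\in\frg$ put $S_V(x,n)=(e^Vx,n-1)$. The function $f_i(e^{nV_i}x)$ is $S_{V_i}$-invariant. Consider more generally a product $b\prod_{V\in\mathcal V}F_V$, where $\mathcal V\subseteq\frg$ is finite and each $F_V$ is $S_V$-invariant and bounded by $1$.

Choose a pivot $V\in\mathcal V$ and let $R$ be the product with $F_V$ omitted. Composition with $S_V^h$ changes $\langle\cdot\rangle$ by $O(|h|/N)$. Averaging over $S_V,\ldots,S_V^H$ and applying the Cauchy--Schwarz inequality gives
\[|\langle F_VR\rangle|^2\leq\E_{h_1}\langle R\cdot(R\circ S_V^{h_1})\rangle+CH/N.\]
The function $F_{V'}\circ S_V^{h_1}$ is invariant under $S_{V''}$, where $V''=\Ad(e^{-h_1V})V'$. So the new product has the same form. Its weight is $b\cdot(b\circ S_V^{h_1})$, and $\mathcal V$ is replaced by
\[\mathcal V'\cup\Ad(e^{-h_1V})\mathcal V',\qquad\hbox{where}\ \mathcal V'=\mathcal V\setminus\{V\}.\]
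It suffices to empty $\mathcal V$ in a bounded number of such steps, whatever shifts occur. Further steps with $V=0$ and $F_V=1$ then make the number of steps exactly $r$.

We claim that, for any coset $\mathcal C$ of $\frg^j$, the set $\mathcal V\cap\mathcal C$ can be emptied using only pivots in $\mathcal C$, in a number of steps bounded in terms of $|\mathcal V|$ and $s$. The case $j=1$ is the one required. For $j=s+1$ one step suffices, since $\Ad(e^{-h_1V})$ is a bijection fixing $V$.

Suppose the claim is known for $j+1$. If $V\in\mathcal C$, then $\Ad(e^{-h_1V})$ fixes $V$ and acts trivially on $\frg^j/\frg^{j+1}$. It therefore maps each coset of $\frg^{j+1}$ inside $\mathcal C$ onto itself. Any such coset which is disjoint from $\mathcal V$ stays so after the step. At most $|\mathcal V|$ of them are occupied initially, and we empty these one at a time by the inductive hypothesis. Each step at most doubles $|\mathcal V|$, so the total number of steps is bounded. \qed

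\subsection{Invariance under shears}

\textbf{Proof of Theorem~\ref{thm:shear}}\quad We may assume that the $f_i$ are Lipschitz, and allow constants to depend on their Lipschitz constants. Put
\[\Psi(x,n,u)=\prod_if_i(e^{uZ_i}e^{nV_i}x),\qquad\Phi(x,n,u)=\tfrac12\big(\Psi(x,n,u+1)-\Psi(x,n,u)\big).\]
The integral of $\Phi(x,n,\cdot)$ over any interval has absolute value at most $1$. Fix an interval $K\subseteq(N,2N]$, with $N$ large, and put
\[w(x)=\frac1N\sum_{n\in K}\Phi(x,n,0).\]
By Lemma~\ref{lem:BC} it suffices to prove that $\|w\|_2\leq CN^{-c}$.

\quad\textbf{Step 1}\quad Let $U=N^{1/(s+1)}$. For $n\in K$ and $|\eps|\leq CUN^{-a}$ we have
\[\Ad(e^{nV_i})(\eps Y)=\eps n^aZ_i+O(U/N).\]
By the Baker--Campbell--Hausdorff formula, the exponential of this vector is $e^Ee^{\eps n^aZ_i}$ with $|E|\leq CU^s/N=C/U$. Hence
\begin{equation}\label{eq:cov}
\Phi(e^{\eps Y}x,n,0)=\Phi(x,n,\eps n^a)+O(1/U).
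\end{equation}
Let $\theta^v=\exp(vUN^{-a}Y)$. Integrating~(\ref{eq:cov}) shows that $w$ satisfies the hypothesis of Theorem~\ref{thm:inv} with $Q=cU$. So, for any fixed $m$, the associated functions $W_x$ satisfy
\begin{equation}\label{eq:Wsmall}
\int\|W_x\|_{U^m}\,\d\mu\leq CU^{-c}.
\end{equation}
Also $|\Ad(e^{nV_i})Y|\leq CN^a$, so each $W_x$ is Lipschitz on $[1/2,5]$ with constant $CU$.

\quad\textbf{Step 2}\quad Let $\beta\in[1,2]$. In the $n$th term of
\[\|w\|_2^2=\frac1N\sum_{n\in K}\int w(x)\Phi(x,n,0)\,\d\mu,\]
replace $x$ by $e^{\eps Y}x$ with $\eps=U(\beta n)^{-a}$. This preserves $\mu$, and~(\ref{eq:cov}) gives
\[\|w\|_2^2=\big\langle W_x(\beta n/N)\,\Phi(x,n,U\beta^{-a})\big\rangle+O(1/U).\]
The shear parameter $U\beta^{-a}$ does not depend on $n$. Thus $\Phi(x,n,U\beta^{-a})$ is half the difference of two products of the kind in Lemma~\ref{lem:PET}.

Apply that lemma with $H=\lceil\eta N\rceil$, where $\eta$ is a small negative power of $U$ to be chosen below. The elements $g_\omega(h)$ do not depend on $\beta$, so we may integrate over $\beta$ to obtain
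\begin{multline*}
\|w\|_2^{2^{r+1}}\leq C\,\E_h\int\Big|\int_1^2\frac1N\sum_{n\in K}\prod_\omega W_{g_\omega(h)x}\Big(\frac{\beta(n-\omega\cdot h)}{N}\Big)\,\d\beta\Big|\,\d\mu(x)\\+C\eta+C/U.
\end{multline*}
All the arguments here lie in $[1/2,5]$. By the Lipschitz bound, the sum over $n$ may be replaced by an integral with error $O(U/N)$.

\quad\textbf{Step 3}\quad Fix $h$ and $x$, and use the variables $\alpha=\beta n/N$ and $\beta$. The inner expression becomes the integral, over a bounded convex region of the plane, of
\[\beta^{-1}\prod_\omega W_{g_\omega(h)x}\Big(\alpha-\frac{\omega\cdot h}{N}\beta\Big).\]
With probability $1-O(\eta)$ we have $|\omega\cdot h|\geq\eta^2N$ for all $\omega\neq0$. In that case Lemma~\ref{lem:vN} bounds the integral by $C\eta^{-2}\|W_x\|_{U^m}^{1/2}$, where $m=2^r$. By~(\ref{eq:Wsmall}),
\[\|w\|_2^{2^{r+1}}\leq C\big(\eta+1/U+\eta^{-2}U^{-c}\big).\]
A sufficiently small negative power of $U$ as the value of $\eta$ completes the proof. \qed

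For groups of step two this already gives a pointwise seminorm estimate for all actions.

\begin{cor}
Suppose that $s=2$ and $k\geq2$. In any $G$-system, and for each $i$, we have $\int M(f_1,\ldots,f_k)\,\d\mu\leq C\nn{f_i}$. Here the seminorm is that of the transformations $\exp[V_i,V_j]$, $j\neq i$.
\end{cor}

\textbf{Proof}\quad Theorem~\ref{thm:shear} with $Y=V_j$ and $a=1$ has $Z_j=0$. Apply Lemma~\ref{lem:chain}, deleting the indices $j\neq i$ one at a time. \qed

\subsection{Completion of the proof of Theorem~\ref{thm:nil}}

\begin{lem}\label{lem:wm}
Let $V\in\frg$ be non-central, or a non-zero element of $[\frg,\frg]$. Then $e^V$ is weakly mixing in every commutator-ergodic system.
\end{lem}

\textbf{Proof}\quad The ideal generated by $V$ contains a non-zero central element $V'$ of $[\frg,\frg]$. The flow $e^{tV'}$ is ergodic, so its eigenspaces are one-dimensional. They are $G$-invariant, so each defines a character of $G$, which must be trivial on $[G,G]$. Hence this flow is weakly mixing.

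By the Mautner phenomenon~\cite[Corollary 5.2]{Aus}, a function on $X\times X$ which is invariant under the flow $e^{tV}$ is invariant under the normal closure of that flow. It is thus invariant under $e^{tV'}$, and so constant. Therefore the flow $e^{tV}$ is weakly mixing, and so is its time-one map. \qed

Now return to the joining $\lambda$, with $f_i$ defined on $X_i$. Call a set $I$ of indices \textbf{good} if $A_N(f_I)\to\prod_{i\in I}\int f_i\,\d\mu_i$ almost everywhere for all bounded $f_i$. Subsets of good sets are good.

\begin{prop}\label{prop:reduce}
Let $X_1,\ldots,X_k$ be commutator-ergodic and let $V_1,\ldots,V_k\in\frg$ be arbitrary. Partition the indices into classes according to the centralizer of $V_i$. If each class is good, then $\{1,\ldots,k\}$ is good.
\end{prop}

\textbf{Proof}\quad We show by induction on $|I|$ that every set $I$ is good. We may assume that $I$ meets two classes. Then there are $i,j\in I$ and $Y\in\frg$ with $[V_i,Y]=0$ and $[V_j,Y]\neq0$. Let $a\geq1$ be maximal such that $\ad(V_l)^aY\neq0$ for some $l\in I$, and define $Z_l$ as in Theorem~\ref{thm:shear}.

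The set $J=\{l\in I:Z_l\neq0\}$ is non-empty and omits $i$, so both $J$ and $I\setminus J$ are good. The averages indexed by $I$ are asymptotically invariant under $(e^{Z_l})_{l\in J}$. Define $F_U$ by~(\ref{eq:FU}), and put $\kappa=\prod_{l\in J}\int f_l\,\d\mu_l$. The function $(F_U-\kappa)^2$ is a finite sum of tensor products. Since $J$ is good, the Cauchy--Schwarz inequality gives
\[\limsup_N\big|A_N(f_I)-\kappa A_N(f_{I\setminus J})\big|^2\leq\int(F_U-\kappa)^2\,\d\Big(\bigotimes_{l\in J}\mu_l\Big)\]
almost everywhere. By Lemma~\ref{lem:wm}, the product of the transformations $e^{Z_l}$, $l\in J$, is ergodic for the product measure. So the right side tends to $0$ as $U\to\infty$. As $I\setminus J$ is good, so is $I$. \qed

\textbf{Proof of Theorem~\ref{thm:nil}}\quad The classes are singletons, which are good by Lemma~\ref{lem:wm} and Birkhoff's theorem. This proves the assertion for~(\ref{eq:disc}). For~(\ref{eq:cts}), apply it to the functions $f_i\circ e^{tV_i}$ for each $t\in[0,1]$, and use Fubini's theorem and dominated convergence. \qed

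\textbf{Remark}\quad Proposition~\ref{prop:reduce} can be combined with results about commuting transformations. For example, suppose that the $T_j=e^{V_j}$ of Theorem~\ref{thm:nil} act on a single commutator-ergodic system and are mixing. By~\cite{OAI}, each tuple $T_j,T_j^2,\ldots,T_j^\ell$ is good. Hence $\E_{n\leq N}\prod_{j\leq k}\prod_{l\leq\ell}f_{jl}(T_j^{ln}x)$ converges almost everywhere to the product of the integrals. \fin

\section{Semisimple groups}\label{sec:ss}

After passing to a finite cover, we may assume that $G$ is a direct product of simple groups. Unipotent polynomial maps have trivial components in the compact factors. The main step is the following, which applies to either kind of average in Theorem~\ref{thm:ss}.

\begin{prop}\label{prop:ss}
Let $S$ be a simple factor of $G$, with Lie algebra $\frs$. Suppose that some $\phi_i$ with $i\in I$ has non-trivial $S$-component. Then there are a non-trivial map $\psi$ among these components and a non-zero nilpotent $Y\in\frs$ with the following property. Let $J$ be the set of $i\in I$ for which $\phi_i$ has $S$-component $\psi$. In every $G$-system, the averages indexed by $I$ are asymptotically invariant under $(e^Y)_{i\in J}$.
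\end{prop}

\subsection{Three estimates for a simple group}

In this subsection `Lipschitz' refers to the action of $S$ only, and `nilpotent' means $\ad$-nilpotent. Give $\frs$ the inner product defined by a Cartan involution, and write $\|g\|$ for the operator norm of $\Ad(g)$. Then $\|g\|=\|g^{-1}\|$.

If $g=k_1\exp(A)k_2$ is a Cartan decomposition with $\|g\|>1$, let $\frs(g)$ be the image under $\Ad(k_1)$ of the highest restricted root space. Its elements $Y'$ are nilpotent and satisfy $|\Ad(g^{-1})Y'|=|Y'|/\|g\|$. The first lemma is a form of the basic step in~\cite{Moz,BEG}.

\begin{lem}\label{lem:elim}
Let $F_j$ be finitely many $L$-Lipschitz functions and let $g_j\in S$. Fix $p\neq q$ with $\Gamma:=\|g_pg_q^{-1}\|>1$, and suppose that $\|g_jg_q^{-1}\|\leq\Theta\Gamma$ for all $j$. Let $Y_p$ be a unit vector in $\frs(g_pg_q^{-1})$, and put
\[Y_j=\Ad(g_jg_p^{-1})Y_p,\qquad F_j^{y,y'}=(F_j\circ e^{yY_j})(F_j\circ e^{y'Y_j}).\]
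Then for $R\geq1$,
\[\Big|\int\prod_jF_j\circ g_j\,\d\mu\Big|^2\leq\E_{y,y'\in[0,R]}\int\prod_{j\neq q}F_j^{y,y'}\circ g_j\,\d\mu+CLR/\Gamma,\]
and each $F_j^{y,y'}$ is $CL(R\Theta)^C$-Lipschitz.
\end{lem}

\textbf{Proof}\quad We have $|Y_q|=1/\Gamma$, and hence $|Y_j|\leq\Theta$ for all $j$. Replacing $x$ by $g_p^{-1}e^{yY_p}g_px$ replaces each $g_jx$ by $e^{yY_j}g_jx$. This changes the $q$th factor by at most $LR/\Gamma$. Average over $y$ and apply the Cauchy--Schwarz inequality. The last assertion holds because $Y_j$ is nilpotent, so that $\|e^{yY_j}\|\leq C(R\Theta)^C$. \qed

Let $\mathsf E$ denote conditional expectation onto the $S$-invariant sets; we use strictly invariant versions. The next lemma is a relative form of the theorem of~\cite{BEG}, and we include its short proof.

\begin{lem}\label{lem:high}
Suppose that $S$ has real rank at least two. If $F_1,\ldots,F_m$ are $L$-Lipschitz and $\|g_jg_l^{-1}\|\geq D>1$ for all $j\neq l$, then
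\[\Big|\int\prod_jF_j\circ g_j\,\d\mu-\int\prod_j\mathsf EF_j\,\d\mu\Big|\leq CL^CD^{-c}.\]
\end{lem}

\textbf{Proof}\quad The case $m=1$ is trivial. The case $m=2$ is the uniform decay of matrix coefficients for representations of $S$ without invariant vectors~\cite{Oh}, in its form for H\"older vectors~\cite[Appendix]{KM}.

For larger $m$, write each $F_j$ as $\mathsf EF_j+(F_j-\mathsf EF_j)$ and expand. An invariant factor can be absorbed into another factor, so by induction we may assume that $\mathsf EF_j=0$ for all $j$. Apply Lemma~\ref{lem:elim} with $(p,q)$ maximizing $\|g_pg_q^{-1}\|$, so that $\Theta=1$. By induction, the square of the integral is at most
\[\E_{y,y'\in[0,R]}\|\mathsf EF_p^{y,y'}\|_1+C(LR)^CD^{-c}.\]
Multiplying by an invariant sign does not change a Lipschitz constant, and $\|e^{yY_p}\|\geq c|y|$. So the case $m=2$ bounds the first term by $CL^CR^{-c}$. Take $R$ to be a small power of $D$. \qed

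In rank one the uniform decay can fail. Theorem~\ref{thm:inv} provides a substitute.

\begin{lem}\label{lem:mob}
Fix a non-zero nilpotent $Y\in\frs$, an integer $m\geq2$ and $L\geq1$. Let $F$ be $L$-Lipschitz, and suppose that $|\int_KF(e^{sY}x)\,\d s|\leq1$ for all $x$ and all intervals $K$. Then for $R\geq1$,
\[\E_{y^0,y^1\in[0,R]^m}\int\prod_{\omega\in\{0,1\}^m}F\big(e^{(y_1^{\omega_1}+\cdots+y_m^{\omega_m})Y}x\big)\,\d\mu\leq CR^{-c}.\]
\end{lem}

\textbf{Proof}\quad By the Jacobson--Morozov Theorem, $e^{sY}$ is the image of the upper unipotent subgroup under a homomorphism from a cover of $\mathrm{SL}_2(\bbR)$. Let $n(\eps)$ be the image of the lower unipotent subgroup. Put $Q=R/\eta$, where $0<\eta\leq1/(m+1)$. For $s\geq0$ and $\sigma=1+s/Q$,
\[\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1/Q&1\end{pmatrix}=\begin{pmatrix}\sigma&0\\1/Q&1/\sigma\end{pmatrix}\begin{pmatrix}1&Q-Q/\sigma\\0&1\end{pmatrix},\]
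and this identity lifts to the cover by continuity. If $s\leq(m+1)R$, then the first matrix on the right is within $O(\eta)$ of the identity. Hence
\[F\big(e^{sY}n(1/Q)x\big)=W_x(\sigma)+O(\eta),\]
where $W_x$ is the function of Theorem~\ref{thm:inv} for $a=1$, $w=F\circ e^{QY}$ and $\theta^v=e^{-QvY}$. The hypothesis of that theorem holds with this $Q$.

In the quantity to be estimated, replace $x$ by $e^{sY}n(1/Q)x$ and average over $s\in[0,R]$. In the notation of Lemma~\ref{lem:box}, we obtain
\[\int\frac1\eta\int_1^{1+\eta}\Box^m_\eta W_x(\sigma)\,\d\sigma\,\d\mu(x)+O(\eta)\leq C\eta^{-m-1}Q^{-c}+C\eta.\]
For large $R$, take $\eta$ to be a small negative power of $R$. \qed

\subsection{Proof of Proposition~\ref{prop:ss}}

\quad\textbf{Step 1}\quad Let $\psi_1,\ldots,\psi_\ell$ be the distinct non-trivial $S$-components of the $\phi_i$, $i\in I$. Let $g_j=g_j(t,t')$ run through the $2\ell+1$ maps given by the identity, the $\psi_l(t)$ and the $\psi_l(t')$.

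Let $d(j,l)$ be the total degree of the matrix polynomial $\Ad(g_jg_l^{-1})$. This polynomial is the identity at the origin, and the centre of $S$ is discrete, so $d(j,l)\geq1$ for $j\neq l$. For any $\gamma\in(0,1/4]$, the sublevel estimate gives
\begin{equation}\label{eq:degs}
T^{d(j,l)-\gamma}\leq\|g_jg_l^{-1}\|\leq CT^{d(j,l)}\qquad\hbox{for all}\ j,l,
\end{equation}
outside a proportion $O(T^{-c\gamma})$ of the pairs $(t,t')\in[T,2T]^2$. The same is true for integer pairs, because a polynomial of degree $d$ varies by $O(T^{d-1})$ on each unit square there.

For choices of $\psi$ and $Y$ to be made below, and for Lipschitz $f_i$, put
\[b(x,t)=\frac12\Big(\prod_{i\in J}f_i(e^Y\phi_i(t)x)-\prod_{i\in J}f_i(\phi_i(t)x)\Big)\prod_{i\in I\setminus J}f_i(\phi_i(t)x).\]
Group together the factors with a common $S$-component. The other components commute with $S$, so
\begin{equation}\label{eq:corr}
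\int b(x,t)b(x,t')\,\d\mu=\int\prod_jF_j\circ g_j\,\d\mu,
\end{equation}
where the $F_j$ depend on $(t,t')$ but are uniformly Lipschitz along $S$. If $p$ is the index with $g_p=\psi(t)$, then $F_p=\frac12(F\circ e^Y-F)$ for some $F$ with $|F|\leq1$. By Lemma~\ref{lem:BC}, it suffices to bound~(\ref{eq:corr}) by $CT^{-c}$ whenever~(\ref{eq:degs}) holds, for one fixed $\gamma$.

If $S$ has rank at least two, then any $\psi$ and $Y$ will do, by Lemma~\ref{lem:high} and the fact that $\mathsf EF_p=0$. Assume from now on that $S$ has rank one.

\quad\textbf{Step 2}\quad The symmetric space of $S$, suitably scaled, has curvature at most $-1$. If $o$ is its base point, then the distance from $g_j^{-1}o$ to $g_l^{-1}o$ is a fixed multiple of $\log\|g_jg_l^{-1}\|$. Divide the four-point inequality for this Gromov hyperbolic space by $\log T$, and use~(\ref{eq:degs}) with $T\to\infty$ and then $\gamma\to0$. For all indices $j,l,p,p'$ this gives
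\[d(j,l)+d(p,p')\leq\max\{d(j,p)+d(l,p'),\ d(l,p)+d(j,p')\}.\]
Choose $(p,p')$ to maximize $d$. Then
\begin{equation}\label{eq:leaf}
d(j,l)\leq\max\{d(j,p),d(l,p)\}\qquad\hbox{for all}\ j,l.
\end{equation}
One of $g_p,g_{p'}$ is not the identity map, and the configuration is symmetric in $t$ and $t'$. So we may assume that $g_p=\psi(t)$ for one of the components $\psi$. This is our choice of $\psi$.

Let $Y$ be a unit vector in the range of the leading coefficient of $\Ad(\psi(t))$. We claim that, whenever~(\ref{eq:degs}) holds and $q\neq p$,
\begin{equation}\label{eq:dir}
\frs(g_pg_q^{-1})\ \hbox{contains a unit vector within}\ CT^{-c_0}\ \hbox{of}\ Y,
\end{equation}
where $c_0>0$ does not depend on $\gamma$.

In rank one, $\Ad(g)/\|g\|$ is within $\|g\|^{-1/2}$ of a partial isometry with range $\frs(g)$. Comparing with the leading coefficient proves~(\ref{eq:dir}) when $g_q$ is the identity. It also shows that $Y$ is a limit of nilpotent elements, and hence nilpotent.

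Next, for $q,q'\neq p$, inequality~(\ref{eq:leaf}) gives $d(p,q)+d(p,q')-d(q,q')\geq1$. By~(\ref{eq:degs}), the Gromov product at $o$ of $g_pg_q^{-1}o$ and $g_pg_{q'}^{-1}o$ is then at least $c\log T-C$. By comparison with the hyperbolic plane, these two points subtend an angle at most $CT^{-c}$ at $o$. The space $\frs(g)$ is a smooth function of the direction from $o$ to $go$. So~(\ref{eq:dir}) holds for every $q\neq p$.

\quad\textbf{Step 3}\quad Apply Lemma~\ref{lem:elim} repeatedly, keeping $p$ and removing the other $m=2\ell$ indices in decreasing order of $d(p,q)$. By~(\ref{eq:degs}) and~(\ref{eq:leaf}), at each stage $\Gamma\geq T^{1/2}$ and we may take $\Theta=CT^\gamma$. At the $j$th stage choose the unit vector $Y^{(j)}$ given by~(\ref{eq:dir}).

Take $R=T^\gamma$. Then the $2^m$th power of~(\ref{eq:corr}) is at most
\[\E_{y^0,y^1\in[0,R]^m}\int\prod_\omega F_p\big(e^{y_1^{\omega_1}Y^{(1)}}\cdots e^{y_m^{\omega_m}Y^{(m)}}x\big)\,\d\mu+CT^{C\gamma-1/2}.\]
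All these vectors are nilpotent and $F_p$ is Lipschitz, so replacing each $Y^{(j)}$ by $Y$ costs at most $CT^{C\gamma-c_0}$. Since $F_p=\frac12(F\circ e^Y-F)$, Lemma~\ref{lem:mob} bounds what remains by $CT^{-c\gamma}$. A sufficiently small $\gamma$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:ss}}

We work on the joining. After merging equal maps and discarding trivial ones, we may assume that the $\phi_i$ are distinct and non-trivial. The \textbf{support} of $\phi_i$ is the set of simple factors in which its component is non-trivial. We prove convergence in all $G$-systems by induction on the multiset of sizes of the supports. This induction is well founded if each step replaces one map by finitely many with smaller supports. The empty family is trivial.

Apply Proposition~\ref{prop:ss} to $I_0=\{1,\ldots,k\}$ and a factor $S_1$ in one of the supports, obtaining $I_1\subseteq I_0$ and $Y_1$. If $I_1$ has more than one element, choose a factor $S_2$ in which its maps do not all agree. Apply the proposition again to obtain $I_2\subsetneq I_1$ and $Y_2$, and continue until $I_r=\{i\}$. The factors $S_1,\ldots,S_r$ are distinct and belong to the support of $\phi_i$. By Lemma~\ref{lem:chain}, in every $G$-system
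\begin{equation}\label{eq:boxbound}
\int M(f_1,\ldots,f_k)\,\d\mu\leq C\nn{f_i},
\end{equation}
where the seminorm is that of the commuting transformations $T_j=e^{Y_j}$.

We now use Host's construction~\cite{Hos}. Starting from $\mu$, form successive relatively independent self-joinings over the invariant $\sigma$-algebras of the diagonal actions of $T_1,\ldots,T_r$. This gives a measure $\mu^*$ on $X^*=X^{\{0,1\}^r}$. Let $T_j^*$ act by $T_j$ on the coordinates with $\omega_j=0$, and trivially on the others. Host proves two facts:
\begin{itemize}
\item the measure $\mu^*$ does not depend on the order of the $T_j$, apart from the corresponding permutation of coordinates;
\item on $X^*$, a bounded function orthogonal to the join of the $T_j^*$-invariant $\sigma$-algebras has zero box seminorm for $T_1^*,\ldots,T_r^*$.
\end{itemize}

By the Howe--Moore Theorem~\cite{HM}, $T_j$ and $S_j$ have the same invariant sets in every $G$-system. So $\mu^*$ is invariant under the diagonal action of $G$. Placing $T_j$ last in the order shows that $\mu^*$ is also invariant under $S_j$ acting only on the coordinates with $\omega_j=0$. Let each $S_j$ act in this way, and let the remaining factors act diagonally. Then $X^*$ is a $G$-system, which extends $X$ through the coordinate $\omega=0$. It suffices to prove convergence there.

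By~(\ref{eq:boxbound}) and Host's second fact, we may replace $f_i$ by its conditional expectation onto the join of the $S_j$-invariant $\sigma$-algebras. By~(\ref{eq:max}) and linearity, we may then assume that $f_i=h_1\cdots h_r$, with each $h_j$ bounded and $S_j$-invariant. But then
\[f_i(\phi_i(t)x)=\prod_{j=1}^rh_j(\phi_{ij}(t)x),\]
where $\phi_{ij}$ is $\phi_i$ with its $S_j$-component deleted. These maps are of the same kind as $\phi_i$ and have smaller supports. The inductive hypothesis gives convergence.

Finally, suppose that the non-compact factors are ergodic on each $X_i$. Then each $T_j$ is mixing on $X_i$, so all the relative products in Host's construction for $X_i$ are direct products. Hence $\nn{f}=|\int f\,\d\mu_i|$ for bounded $f$ on $X_i$. By~(\ref{eq:boxbound}) we may replace $f_i$ by its integral, and induction on $k$ identifies the limit. \qed

\section{Further questions}\label{sec:ques}

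Does Theorem~\ref{thm:shear} extend to polynomial maps into a nilpotent group? Linearity was used in Lemma~\ref{lem:PET}, where it makes the elements $g_\omega(h)$ independent of $n$. For non-linear maps they depend on $n$, and the reduction to a planar integral in Step 3 of the proof is lost.

Can commutator-ergodicity be removed from Proposition~\ref{prop:reduce}, in the sense that convergence for all commuting flows would imply convergence for all one-parameter subgroups in all nilpotent actions? This seems to require a description of the functions on a limit joining that are invariant under a shear.

\appendix

\section{Two inequalities for Gowers norms}

Let $\mathcal C$ denote complex conjugation. For a bounded, compactly supported $g$ on $\bbR$, an integer $r\geq2$ and $\eta>0$, put
\[\Box^r_\eta g(s)=\E_{y^0,y^1\in[0,\eta]^r}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}g(s+y_1^{\omega_1}+\cdots+y_r^{\omega_r}).\]
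This is non-negative for every $s$.

\begin{lem}\label{lem:box}
We have $\int_\bbR\Box^r_\eta g(s)\,\d s\leq\eta^{-r}\|g\|_{U^r}^{2^r}$.
\end{lem}

\textbf{Proof}\quad The left side equals $|\iint\Delta_hg(s)\prod_j\kappa(h_j)\,\d s\,\d h|$, where $\kappa$ is the density of $y_j^1-y_j^0$. We have $\widehat\kappa\geq0$ and $\int\widehat\kappa=\kappa(0)=1/\eta$. Expand each $\kappa$ by Fourier inversion, and write $e(\xi h_j)=e(\xi(s+h_j))e(-\xi s)$. Now use the Gowers--Cauchy--Schwarz inequality and the invariance of the $U^r$ norm under modulation. \qed

\begin{lem}\label{lem:vN}
Let $r\geq2$ and $0<\eps\leq1$, and let $K\subseteq[-B,B]^2$ be convex. Let $L_0,\ldots,L_r$ be linear forms on $\bbR^2$ with coefficients at most $B$ in size, such that $|\det(L_0,L_j)|\geq\eps$ for $j\geq1$. If $|g_j|\leq1$ for all $j$ and $g_0$ has compact support, then
\[\Big|\int_K\prod_{j=0}^rg_j(L_jz)\,\d z\Big|\leq C(r,B)\,\eps^{-1}\|g_0\|_{U^r}^{1/2}.\]
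\end{lem}

\textbf{Proof}\quad We may assume that $\|g_0\|_{U^r}\leq1$. Choose $v_j$ with $L_jv_j=0$ and $L_0v_j=1$, so that $|v_j|\leq C/\eps$. For $0<\eta\leq1$ and $y\in[0,\eta]^r$, translating $z$ in the integrand by $\sum_jy_jv_j$ changes the integral by $O(\eta/\eps)$.

Average over $y$. The $j$th factor does not depend on $y_j$, so $r$ applications of the Cauchy--Schwarz inequality bound the average at $z$ by $\Box^r_\eta g_0(L_0z)^{1/2^r}$. Since $|L_0|\geq\eps/C$, H\"older's inequality and Lemma~\ref{lem:box} bound the integral by
\[C\eps^{-1}\big(\eta+\eta^{-1/2}\|g_0\|_{U^r}\big).\]
Take $\eta=\|g_0\|_{U^r}^{1/2}$. \qed

\end{document}
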